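\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[round]{natbib}

\newtheorem{thm}{Theorem}
\newtheorem{lm}{Lemma}
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\A}{\alpha}
\newcommand{\ep}{\epsilon}
\newcommand{\E}{\mathrm{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sym}{\operatorname{sym}}

\title{Learning sums of ReLUs in polynomial time under outliers:\\ a density power weighting approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the estimation of a one-hidden-layer network with nonnegative output weights and no intercepts from Gaussian covariates. For ReLU units, it has been an open problem whether error $\ep$ can be attained in time polynomial in the dimension $d$, the width $k$ and $1/\ep$. We answer this question affirmatively, with an improper estimator whose cost does not depend on $k$. The estimator builds its features sequentially and selects them by averages of density power divergence scores. We first establish an error bound for a class of unknown activation functions. We then show that the estimator can be made to tolerate a fraction of arbitrary outliers that is polynomial in $\ep$ and free of $d$, and we also treat independent errors having no moments. The results apply to ReLU, leaky ReLU, softplus, GELU and SiLU networks.
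\end{abstract}

\section{Introduction}\label{Sec:intro}

Networks with one hidden layer are among the basic models of high-dimensional regression. The standard example is a sum of rectified linear units (ReLUs),
\begin{equation}\label{relu}
F(z)=\sum_{j=1}^k w_j\max(v_j'z,0),\qquad z\in\R^d,
\end{equation}
where the $v_j$ are unit vectors and $\sum_j|w_j|\le1$. A sample of polynomial size determines such a function to within $L^2$ error $\ep$. Computing an estimate is much harder, even when the covariates are standard normal, as they are throughout this paper.

Many polynomial time algorithms require the directions $v_j$ to be nondegenerate. See, for example, \cite{GLM}, \cite{BJW} and \cite{ATV}. For arbitrary directions and weights of both signs, time $(d/\ep)^{\mathrm{poly}(k)}$ is attainable \citep{CN}, and polynomial time is excluded under cryptographic assumptions \citep{LZZ}.

We are concerned with the case $w_j\ge0$, with arbitrary directions. \cite{DKKZ} obtained the running time $\mathrm{poly}(d/\ep)+(k/\ep)^{O(k^2)}$, and \cite{DK20} reduced it to $\mathrm{poly}(d)(k/\ep)^{O(\log^2k)}$. \cite{CKM} called the existence of a polynomial time algorithm a major open question. Extending a tensor compression method of \cite{LL}, \cite{DK24} then obtained the bound $\mathrm{poly}(d,k)2^{\mathrm{poly}(1/\ep)}$. The related question for Gaussian location mixtures has recently been answered by \cite{DD}. For the model (\ref{relu}), however, the last two bounds are the best known to us, and neither is polynomial in all three parameters.

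The difficulty is that a ReLU must be approximated by polynomials of degree $\mathrm{poly}(1/\ep)$, and the variance bounds of the implicit tensor estimators are exponential in the degree. Outliers aggravate the problem, since one atypical covariate can dominate a sample average of such polynomials.

Our treatment of these averages is taken from robust sequential analysis. To monitor a parameter change, \cite{Song} fits a model to historical data and evaluates on newly arrived data the score of the density power (DP) divergence of \cite{BHHJ}. This score multiplies each contribution by a power $f^\A$ of the model density. It thereby suppresses outlying observations while remaining close to the ordinary score for small $\A$. We repeat this scheme over many stages. At each stage, the features fitted to the earlier batches are evaluated on a new batch through the DP divergence (DPD) score, and the result determines the next features.

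The aim of this paper is to show that such a procedure learns (\ref{relu}) with $w_j\ge0$ in time $\mathrm{poly}(d,1/\ep)$, whatever the width. Besides the weights, we borrow the stagewise compression onto leading eigenvectors from \cite{LL} and \cite{DK24}, and the conditional negative definiteness of $|s-t|$ from \cite{Sch}. The new step is to write each covariate as the difference of two independent random walks and to let the features read the increments one at a time. The features are then exactly orthonormal at every stage, and the squared errors of successive stages merely add up.

Section \ref{Sec:2} constructs the estimator and states its error bound. Section \ref{Sec:3} deals with heavier contamination and gives the application to ReLU and related networks. Section \ref{Sec:con} concludes, and all proofs are collected in the Appendix.

\section{DP divergence based estimator for positive networks}\label{Sec:2}

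We begin with the DPD score and then describe the model. A prime denotes transposition, $\|\cdot\|$ is the Euclidean norm of a vector or the Frobenius norm of a matrix, and $\|\cdot\|_r$ is the $L^r$ norm of a random variable. Functions on $\R^d$ are evaluated at $Z\sim N(0,I_d)$ when this norm is taken. We write $\sym(A)=(A+A')/2$. Running times refer to real arithmetic, with elementary functions and normal random numbers at unit cost and symmetric eigendecomposition at polynomial cost.

For a family of densities $f_\theta$ and $\A>0$, the DPD loss of \cite{BHHJ} is
\[
l_\A(x;\theta)=\int f_\theta^{1+\A}(y)\,dy-\Big(1+\frac1\A\Big)f_\theta^\A(x).
\]
For the family $N(\theta,I)$ in any dimension, $-\partial_\theta l_\A(x;0)$ is a positive multiple of
\[
\psi_\A(x)=x\exp(-\A\|x\|^2/2),
\]
which we call the DPD score. Since $1-e^{-u^2/2}\le u$ for $u\ge0$, it satisfies
\begin{equation}\label{psi}
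\|\psi_\A(x)\|\le\A^{-1/2}\qquad\text{and}\qquad\|x-\psi_\A(x)\|\le\A^{1/2}\|x\|^2 .
\end{equation}

Let $\mathcal A$ be the class of functions
\begin{equation}\label{act}
\sigma(t)=\int_0^\infty(1-\cos\lambda t)\,q(\lambda)\,d\lambda,\qquad q\ \text{nonincreasing},\quad 0\le q(\lambda)\le\frac{2}{\pi\lambda^2}.
\end{equation}
The largest admissible $q$ gives $\sigma(t)=|t|$, so $0\le\sigma(t)\le|t|$ for every $\sigma\in\mathcal A$. Let $\mathcal F_d$ be the class of functions
\begin{equation}\label{model}
F(z)=a+b'z+\sum_{j=1}^kw_j\sigma_j(v_j'z),\qquad w_j\ge0,\quad\sum_{j=1}^kw_j\le1,\quad\|v_j\|=1,\quad\sigma_j\in\mathcal A,
\end{equation}
where $a\in\R$, $b\in\R^d$ and $k$ are arbitrary. We denote by $q_j$ the function representing $\sigma_j$ in (\ref{act}). None of these quantities is known. As $\max(t,0)=(t+|t|)/2$, the class contains (\ref{relu}) whenever $w_j\ge0$.

Let $P$ be the law of an uncontaminated pair $(Z,Y)$. Expectations refer to $P$ unless stated otherwise. We assume the following.
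\begin{enumerate}
\item[\bf A1.] $Z\sim N(0,I_d)$, and $\|\E(Y^2|Z)\|_2\le B^2$ for a known $B\ge1$.
\item[\bf A2.] $\|\E(Y|Z)-F(Z)\|_2\le\rho$ for some $F\in\mathcal F_d$.
\item[\bf A3.] The observations $(Z_t,Y_t)$ are i.i.d.\ from a law $\tilde P$ with $\sup_D|\tilde P(D)-P(D)|\le\gamma$.
\end{enumerate}
Assumption {\bf A3} covers $\tilde P=(1-\gamma)P+\gamma P_1$ for any law $P_1$, so outliers may occur in both covariates and responses. The open problem in Section \ref{Sec:intro} concerns the case $\rho=\gamma=0$.

\subsection{Sequential construction of the estimator}

Fix an integer $\Lambda\ge10$, which governs the accuracy, and $\delta\in(0,1)$. Put
\begin{equation}\label{par}
\begin{gathered}
T=\Lambda^6,\qquad m=\Lambda^9,\qquad\eta=\Lambda^{-9},\qquad p=(m+1)(d+1),\qquad\A=\frac{\eta^4}{pB^4},\\
n=\Big\lceil\frac{2(T+1)}{\delta\A^3\eta^2}\Big\rceil,\qquad N=\Big\lceil\frac{8B^2\Lambda^2}{\delta}\Big\rceil .
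\end{gathered}
\end{equation}
The data consist of $T+1$ batches of $n$ observations, numbered $0,\ldots,T$.

At stage $l$, a covariate $z$ is split as follows. Draw $\zeta=(\zeta_1,\ldots,\zeta_{2l})$ with independent $N(0,I_d)$ entries, let $\bar\zeta$ be their average, and set
\begin{equation}\label{split}
G_r=\frac{z}{\sqrt{2l}}+\zeta_r-\bar\zeta,\qquad G_r^*=-\Big(\frac{z}{\sqrt{2l}}+\zeta_{l+r}-\bar\zeta\Big),\qquad r=1,\ldots,l.
\end{equation}
Then $z=S_l-S_l^*$, where $S_l=(2l)^{-1/2}\sum_{r\le l}G_r$ and $S_l^*=(2l)^{-1/2}\sum_{r\le l}G_r^*$. For any function of $(G_1,\ldots,G_l)$, a star indicates the same function evaluated at $(G_1^*,\ldots,G_l^*)$.

We construct vector valued functions $\Phi_l$ of $(G_1,\ldots,G_l)$, starting from $\Phi_0=1$. For $l=1,\ldots,T$, we take three steps.
\begin{enumerate}
\item[(i)] Form the Kronecker product $\Psi_l=\Phi_{l-1}(G_1,\ldots,G_{l-1})\otimes(1,G_l')'$. Its first coordinate is $1$. Denote the vector of its other coordinates by $\Psi_l^\circ$.
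\item[(ii)] Split each covariate in batch $l$ by (\ref{split}), using a new $\zeta$ each time. With $\Psi_{l,t}$ and $\Psi_{l,t}^*$ the resulting values, compute
\begin{equation}\label{Ahat}
\hat A_l=\sym\Big\{\frac1n\sum_{t\in\text{batch }l}\psi_\A(Y_t)\,\psi_\A(\Psi_{l,t})\,\psi_\A(\Psi_{l,t}^*)'\Big\}.
\end{equation}
\item[(iii)] Let $\hat M_l$ be $-\hat A_l$ with its first row and column deleted. Let the rows of $U_l$ be orthonormal eigenvectors for the $m$ largest eigenvalues of $\hat M_l$, or for all of them if there are fewer than $m$. Set $\Phi_l=(1,(U_l\Psi_l^\circ)')'$.
\end{enumerate}
Thus $\Phi_l$ has at most $m+1$ coordinates and $\Psi_l$ has at most $p$. From batch $0$ we compute $\hat b=n^{-1}\sum_t\psi_\A(Y_t)\psi_\A(Z_t)$. Finally, we draw and store $N$ independent copies $\zeta^{(1)},\ldots,\zeta^{(N)}$ of $\zeta$ for $l=T$. Writing $\Psi_T(z,\zeta)$ and $\Psi_T^*(z,\zeta)$ for the values given by (\ref{split}), we define
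\begin{equation}\label{Fhat}
\hat F(z)=\hat b'z+\frac1N\sum_{s=1}^N\Psi_T(z,\zeta^{(s)})'\,\hat A_T\,\Psi_T^*(z,\zeta^{(s)}).
\end{equation}
This is a polynomial of degree at most $2T$. It is never expanded into monomials, but is evaluated through the matrices $U_l$.

\subsection{Error bound for the DPD based estimator}

Our main result is the following.

\begin{thm}\label{thm1}
Let {\bf A1}--{\bf A3} hold with $\rho\le\eta$ and $\gamma\le\eta\A^{3/2}$. Then, with probability at least $1-\delta$,
\[
\|\hat F-F\|_2\le10/\Lambda .
\]
The sample size is $O(\delta^{-1}d^3B^{12}\Lambda^{165})$, and $\hat F$ is constructed and evaluated in time polynomial in $d$, $B$, $\Lambda$ and $1/\delta$. None of these bounds depends on $k$.
\end{thm}

\begin{remark}
The matrix (\ref{Ahat}) corresponds to the detector of \cite{Song}, with the earlier batches in the role of the historical data. We control only the second moments of the features, and at an outlying covariate the features can be arbitrarily large. By (\ref{psi}), every weighted summand is nevertheless bounded by $\A^{-3/2}$, and second moments suffice to bound the bias caused by the weights (Lemma \ref{lm.dpd}). The tuning parameter $\A$ balances these two effects.
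\end{remark}

\begin{remark}
The two structural conditions on $F$ have separate uses. Nonnegative weights make the matrix estimated by $\hat M_l$ positive semidefinite, so that different units cannot cancel in it. Monotonicity of $q_j$ ensures that a unit which contributes at a high frequency is also visible at all lower frequencies, through which the earlier stages pass.
\end{remark}

\section{DP divergence based estimator under heavier contamination}\label{Sec:3}

The contamination level allowed in Theorem \ref{thm1} decreases with $d$. We now remove this dependence, then consider gross errors in the responses, and finally turn to concrete networks.

\subsection{A contamination level free of the dimension}

We first project the covariates onto a subspace determined by the Hermite coefficients of degrees one and two, as \cite{DKKZ} did for uncontaminated data. These coefficients are estimated with the following result of \citet[Theorem 3.2]{DKKLMS}.

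\begin{prop}\label{filter}
There are absolute constants $C_0,\gamma_0>0$ with the following property. Let a distribution on $\R^D$, $D\ge2$, have covariance matrix at most $\tau^2I_D$, and let $0<\gamma_1\le\gamma_0$. Draw an i.i.d.\ sample of a suitable size of order $\gamma_1^{-1}D\log D$, and replace at most a fraction $\gamma_1$ of it arbitrarily. Given these data, $\tau$ and $\gamma_1$, a polynomial time algorithm estimates the mean to within $C_0\tau\sqrt{\gamma_1}$ with probability at least $9/10$.
\end{prop}

\begin{thm}\label{thm2}
There is an absolute constant $c>0$ with the following property. Let $\ep\in(0,1)$, and let {\bf A1}--{\bf A3} hold with $\rho\le c\,\ep^9$ and $\gamma\le c\,\ep^{86}B^{-6}$. From
\[
O\big(d^2\log(2d)\,B^4\ep^{-24}+B^{12}\ep^{-183}\big)
\]
observations, one can compute in time polynomial in $d$, $B$ and $1/\ep$ an estimate $\hat F$ such that $\|\hat F-F\|_2\le\ep$ with probability at least $3/4$.
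\end{thm}

\subsection{Gross errors in the responses}

When the errors are independent of the covariates, up to half of them may be gross errors, and any accuracy remains attainable. The intercept $a$ is then confounded with the location of the errors, so $F$ is estimated up to a constant.

\begin{thm}\label{thm3}
Let the observations be i.i.d.\ copies of $(Z,Y)$, where $Z\sim N(0,I_d)$, $Y=F(Z)+e$, and $F\in\mathcal F_d$ has $a=0$ and $\|b\|\le1$. Assume only that $e$ is independent of $Z$ and that $P(|e|\le s)\ge1/2$ for a known $s\ge1$. For $\ep\in(0,1)$, one can compute, with sample size and time polynomial in $d$, $s$ and $1/\ep$, an estimate $\hat F$ such that $\inf_{u\in\R}\|\hat F-F-u\|_2\le\ep$ with probability at least $3/4$.
\end{thm}

\subsection{Application to ReLU and related networks}

Each activation function $\varphi$ in Table \ref{tab} is the sum of a linear function and a member of $\mathcal A$. This leads to the answer to the question in Section \ref{Sec:intro}.

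\begin{table}[ht]
\centering
\caption{Activation functions and the functions $q$ of their even parts.}\label{tab}\vspace{0.1cm}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lll}
\toprule
Name & $\varphi(t)$ & $\pi\lambda^2q(\lambda)$\\
\midrule
ReLU & $\max(t,0)$ & $1$\\
Leaky ReLU & $\max(t,\kappa t)$, $0\le\kappa\le1$ & $1-\kappa$\\
Softplus (centered) & $\log\{(1+e^t)/2\}$ & $\pi\lambda/\sinh(\pi\lambda)$\\
GELU & $t\,P\{N(0,1)\le t\}$ & $(1+\lambda^2)e^{-\lambda^2/2}$\\
SiLU & $t/(1+e^{-t})$ & $(\pi\lambda)^2\cosh(\pi\lambda)/\sinh^2(\pi\lambda)$\\
\bottomrule
\end{tabular}
\end{table}

\begin{thm}\label{thm4}
Let $F(z)=\sum_{j=1}^ka_j\varphi_j(u_j'z)$, where $a_j\ge0$, $\sum_ja_j\|u_j\|\le1$, and each $\varphi_j$ is an unknown entry of Table \ref{tab}. Let $Z\sim N(0,I_d)$, $\E(Y|Z)=F(Z)$ and $\mathrm{Var}(Y|Z)\le s^2$ for a known $s$. Then {\bf A1} and {\bf A2} hold with $B^2=2+s^2$ and $\rho=0$. Consequently, for all $k$ and all $\ep,\delta\in(0,1)$, an estimate satisfying $\|\hat F-F\|_2\le\ep$ with probability at least $1-\delta$ can be computed from i.i.d.\ copies of $(Z,Y)$ with sample size and time
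\[
\mathrm{poly}(d,\,1+s,\,1/\ep,\,1/\delta).
\]
For $\delta=1/4$, the same is true under {\bf A3} with $\gamma\le c\,\ep^{86}(2+s^2)^{-3}$.
\end{thm}

\begin{remark}
For ReLU units, $\|F\|_2\ge\E F(Z)=(2\pi)^{-1/2}\sum_ja_j\|u_j\|$. The normalization in Theorem \ref{thm4} therefore only fixes the scale of $F$.
\end{remark}

\begin{remark}\label{rm.hard}
Theorem \ref{thm1} is unlikely to extend to units with intercepts. \cite{SZB} showed that, for $\lambda$ a large multiple of $\sqrt d$, learning $\cos(\lambda v'Z)$ in polynomial time under adversarial response errors of inverse polynomial size would yield a polynomial time quantum algorithm for worst-case lattice problems. Complete $v$ to an orthonormal basis. Then $\|z\|^2/2+\lambda^{-2}\cos(\lambda v'z)$ is a sum of $d$ functions of one coordinate each, with second derivatives in $[0,2]$. On $[-d,d]$, each of them is an affine function plus a nonnegative mixture of shifted ReLUs of total weight at most $4d$, and the region outside contributes an exponentially small $L^2$ error. A version of Theorem \ref{thm1} with intercepts would thus learn the cosine.
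\end{remark}

\section{Concluding remark}\label{Sec:con}

We have shown that nonnegative sums of ReLUs can be learned from Gaussian covariates in time polynomial in the dimension and the inverse accuracy, independently of the width. The same estimator covers several other activation functions without knowing them, and its density power weights give a guarantee under contamination.

The estimator is improper, since it returns a compactly represented polynomial and not a network of the original form. The exponents have not been optimized and are too large for the stated tuning to be practical, and we report no numerical study. Better exponents, and an error proportional to the misspecification $\rho$, are left for future work.

\section{Appendix}

This appendix proves Theorems \ref{thm1}--\ref{thm4}. Three elementary lemmas come first.

\begin{lm}\label{lm.split}
Apply (\ref{split}) to $Z\sim N(0,I_d)$, with $\zeta$ independent of $Z$. Then the $2l$ vectors $G_r,G_r^*$ are independent $N(0,I_d)$. For fixed $U_1,\ldots,U_l$ with orthonormal rows, each of $\Phi_l$, $\Psi_l$ and $\Psi_l\otimes\Psi_l^*$ has orthonormal coordinates in $L^2$.
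\end{lm}
\begin{proof}
The vectors $Z/\sqrt{2l}+\zeta_r-\bar\zeta$, $r\le2l$, are centered and jointly normal. The covariance of the $r$th and $s$th is $\{(2l)^{-1}+1(r=s)-(2l)^{-1}\}I_d$, which proves the first claim. Orthonormality of coordinates is preserved by Kronecker products of independent vectors and by matrices with orthonormal rows. The second claim follows by induction.
\end{proof}

\begin{lm}\label{lm.eig}
Let $M$ be positive semidefinite with $\tr M\le1$, and let $\hat M$ be symmetric with $\|\hat M-M\|\le\kappa$. If $x$ is orthogonal to orthonormal eigenvectors for the $r$ largest eigenvalues of $\hat M$, then $x'Mx\le(r^{-1}+2\kappa)\|x\|^2$.
\end{lm}
\begin{proof}
If $M$ has order at most $r$, then $x=0$. Otherwise its $(r+1)$st eigenvalue is at most $1/r$. By Weyl's inequality, $x'\hat Mx\le(r^{-1}+\kappa)\|x\|^2$, and $x'Mx\le x'\hat Mx+\kappa\|x\|^2$.
\end{proof}

For $F$ as in (\ref{model}), define a measure $\mu$ on $\R^d$ and a function $C$ by
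\[
\int g\,d\mu=\sum_{j=1}^kw_j\int_{1/\Lambda}^{\Lambda}g(\lambda v_j)\,q_j(\lambda)\,d\lambda,\qquad C(z)=\int\cos(\xi'z)\,\mu(d\xi).
\]

\begin{lm}\label{lm.band}
We have $\mu(\R^d)\le\Lambda$ and $\int\|\xi\|^4\mu(d\xi)\le\Lambda^3$. Moreover, for some constant $a_1$,
\[
F(z)=a_1+b'z-C(z)+R(z),\qquad\|R\|_2\le1.2/\Lambda .
\]
\end{lm}
\begin{proof}
The first two bounds follow from $q_j(\lambda)\le2/(\pi\lambda^2)$. In (\ref{act}), the range $\lambda<1/\Lambda$ contributes a function between $0$ and $t^2/(\pi\Lambda)$, whose norm at $t=v_j'Z$ is at most $\sqrt3/(\pi\Lambda)$. The range $\lambda>\Lambda$ contributes a constant plus a function bounded by $2/(\pi\Lambda)$. The middle ranges, summed with the weights $w_j$, give $\mu(\R^d)-C(z)$. Finally, $(2+\sqrt3)/\pi<1.2$.
\end{proof}

\subsection{Lemmas and proofs for Section \ref{Sec:2}}

The assumptions of Theorem \ref{thm1} are in force in this subsection.

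\begin{lm}\label{lm.dpd}
Let $\zeta$ be independent of $(Z,Y)$. Let $\Xi=\Xi(Z,\zeta)$ have orthonormal coordinates, and let $\omega=\omega(Z,\zeta)\in[0,1]$ satisfy $\E(1-\omega)\le\A p$ and, at every point, $\|\omega\Xi\|\le1/\A$. Compute $\omega_t$ and $\Xi_t$ from $n$ observations drawn from $\tilde P$, with independent copies of $\zeta$. Then, with probability at least $1-\delta/\{2(T+1)\}$,
\[
\Big\|\frac1n\sum_{t=1}^n\psi_\A(Y_t)\,\omega_t\,\Xi_t-\E[F(Z)\Xi]\Big\|\le6\eta .
\]
\end{lm}
\begin{proof}
Let $g=\E\{\psi_\A(Y)|Z\}$. Since $g^2\le\E(Y^2|Z)$, we have $\|g\|_4\le B$. Also $\|1-\omega\|_4^4\le\E(1-\omega)\le\A p$. By H\"older's inequality, (\ref{psi}), {\bf A1} and {\bf A2},
\[
\|g\omega-F\|_2\le\|g(1-\omega)\|_2+\|g-\E(Y|Z)\|_2+\rho\le B(\A p)^{1/4}+\A^{1/2}B^2+\rho\le3\eta .
\]
As $\E[\psi_\A(Y)\omega\Xi]=\E[g\omega\Xi]$, Bessel's inequality shows that this vector is within $3\eta$ of $\E[F\Xi]$. The summand has norm at most $\A^{-3/2}$ at every point. Hence its means under $P$ and $\tilde P$ differ by at most $2\gamma\A^{-3/2}\le2\eta$. By Chebyshev's inequality, the average differs from its mean under $\tilde P$ by more than $\eta$ with probability at most $(n\A^3\eta^2)^{-1}\le\delta/\{2(T+1)\}$.
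\end{proof}

From here on, expectations involving features are taken with the matrices $U_l$ held fixed. Let $F_0(z)=F(z)-b'z$ be the even part of $F$, and put
\[
A_l=\E\big[F_0(S_l-S_l^*)\,\Psi_l\Psi_l^{*\prime}\big].
\]
Let $M_l$ be $-A_l$ with its first row and column deleted. Exchanging the starred and unstarred increments changes the sign of $S_l-S_l^*$ and transposes $\Psi_l\Psi_l^{*\prime}$. Therefore
\begin{equation}\label{symA}
A_l=\sym\E\big[F(S_l-S_l^*)\,\Psi_l\Psi_l^{*\prime}\big].
\end{equation}

\begin{lm}\label{lm.psd}
For $h=x'\Psi_l^\circ$,
\begin{equation}\label{psd}
x'M_lx=\sum_{j=1}^kw_j\int_0^\infty\big|\E[h\exp(\ii\lambda v_j'S_l)]\big|^2q_j(\lambda)\,d\lambda .
\end{equation}
In particular, $M_l$ is positive semidefinite, and $\tr M_l\le1$.
\end{lm}
\begin{proof}
Since $\E h=0$, and $(h,S_l)$ and $(h^*,S_l^*)$ are i.i.d., we have $\E[hh^*]=0$ and
\[
-\E\big[\{1-\cos\lambda v_j'(S_l-S_l^*)\}hh^*\big]=\big|\E[h\exp(\ii\lambda v_j'S_l)]\big|^2 .
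\]
Integrating against $w_jq_j$ and summing gives (\ref{psd}). Fubini's theorem applies because $1-\cos\ge0$ and $\E[\sigma_j(v_j'Z)|hh^*|]\le\|h\|_2^2$. The coordinates of $\Psi_l^\circ$ are orthonormal and centered, and $v_j'S_l\sim N(0,1/2)$. By Bessel's inequality, the sum of the squared moduli over these coordinates is at most $1-e^{-\lambda^2/2}$. Thus
\[
\tr M_l\le\sum_jw_j\int_0^\infty(1-e^{-\lambda^2/2})q_j(\lambda)\,d\lambda=\sum_jw_j\E\sigma_j(v_j'Z)\le1. \qedhere
\]
\end{proof}

The next lemma is the main step. Let $\mathcal H_l$ be the real Hilbert space of square integrable functions of $(G_1,\ldots,G_l)$, and let $V_l\subset\mathcal H_l$ be the span of the coordinates of $\Phi_l$. Define
\[
e_{l,\xi}=\exp\Big(\frac{\ii}{\sqrt{2T}}\sum_{r=1}^l\xi'G_r\Big),\qquad J_l(h)=\Big\{\int\big|\E[h\,e_{l,\xi}]\big|^2\mu(d\xi)\Big\}^{1/2}.
\]
Then $J_l$ is a seminorm on $\mathcal H_l$. Let $\Delta_l$ be the supremum of $J_l(h)^2$ over $h\in V_l^\perp$ with $\|h\|_2\le1$.

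\begin{lm}\label{lm.rec}
If $\|\hat A_l-A_l\|\le6\eta$ for $l=1,\ldots,T$, then $\Delta_T\le27\Lambda^{-3}$.
\end{lm}
\begin{proof}
We have $\Delta_0=0$, since $V_0=\mathcal H_0$ consists of the constants. Fix $l\ge1$. Let $\mathcal L$ be the space of square integrable functions of $G_l$, and let $W\subset\mathcal L$ consist of the affine ones. Then $\mathcal H_l=\mathcal H_{l-1}\otimes\mathcal L$, and the coordinates of $\Psi_l$ span $V_{l-1}\otimes W$. Every $h\in V_l^\perp$ thus has an orthogonal decomposition $h=h_1+h_2+h_3$ with
\[
h_1\in V_{l-1}^\perp\otimes\mathcal L,\qquad h_2\in V_{l-1}\otimes W^\perp,\qquad h_3\in(V_{l-1}\otimes W)\cap V_l^\perp .
\]
Write $e_{l,\xi}=e_{l-1,\xi}\,e^{\ii y}$, where $y=\xi'G_l/\sqrt{2T}$.

For almost every value of $G_l$, the function $h_1$ of the remaining variables belongs to $V_{l-1}^\perp$. Using $|e^{\ii y}|=1$, Jensen's inequality and the independence of the increments,
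\begin{equation}\label{h1}
J_l(h_1)^2\le\E\int\big|\E[h_1e_{l-1,\xi}\,|\,G_l]\big|^2\mu(d\xi)\le\Delta_{l-1}\|h_1\|_2^2 .
\end{equation}

For almost every $(G_1,\ldots,G_{l-1})$, the function $h_2$ is orthogonal to the affine functions of $G_l$. Hence $\E[h_2e_{l,\xi}]=\E[h_2e_{l-1,\xi}(e^{\ii y}-1-\ii y)]$. Since $|e^{\ii y}-1-\ii y|\le y^2/2$, the Cauchy--Schwarz inequality and Lemma \ref{lm.band} give
\begin{equation}\label{h2}
J_l(h_2)^2\le\|h_2\|_2^2\int\frac{3\|\xi\|^4}{16T^2}\,\mu(d\xi)\le\frac{\Lambda^3}{T^2}\|h_2\|_2^2 .
\end{equation}

Finally, $h_3=x'\Psi_l^\circ$ with $U_lx=0$ and $\|x\|=\|h_3\|_2$. Lemmas \ref{lm.eig} and \ref{lm.psd} give $x'M_lx\le13\eta\|x\|^2$. Put $s=\sqrt{l/T}\le1$, so that $e_{l,\xi}=\exp(\ii s\xi'S_l)$. Substituting $u=s\lambda$, and then using $q_j(u/s)\le q_j(u)$ and (\ref{psd}), we obtain
\begin{equation}\label{h3}
J_l(h_3)^2\le\frac1s\sum_jw_j\int_0^\infty\big|\E[h_3\exp(\ii uv_j'S_l)]\big|^2q_j(u/s)\,du\le\frac{x'M_lx}{s}\le13\eta\sqrt{\frac Tl}\,\|h_3\|_2^2 .
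\end{equation}

Now $J_l(h)\le J_l(h_1)+J_l(h_2)+J_l(h_3)$ and $\|h\|_2^2=\|h_1\|_2^2+\|h_2\|_2^2+\|h_3\|_2^2$. By (\ref{h1})--(\ref{h3}) and the Cauchy--Schwarz inequality,
\[
\Delta_l\le\Delta_{l-1}+\Lambda^3T^{-2}+13\eta\sqrt{T/l}.
\]
As $\sum_{l\le T}l^{-1/2}\le2\sqrt T$, summation yields $\Delta_T\le\Lambda^3/T+26\eta T=27\Lambda^{-3}$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
Given everything drawn before stage $l$, the function $\Psi_l$ is fixed and batch $l$ is an i.i.d.\ sample from $\tilde P$. Apply Lemma \ref{lm.dpd} with
\[
\Xi=\Psi_l\otimes\Psi_l^*,\qquad\omega=\exp\{-\A(\|\Psi_l\|^2+\|\Psi_l^*\|^2)/2\}.
\]
Its conditions follow from Lemma \ref{lm.split}, $\E\|\Psi_l\|^2\le p$ and (\ref{psi}). Apply it also to batch $0$ with $\Xi=Z$ and $\omega=\exp(-\A\|Z\|^2/2)$, noting that $\E[F(Z)Z]=b$. By (\ref{symA}) and a union bound, with probability at least $1-\delta/2$,
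\begin{equation}\label{good}
\|\hat b-b\|\le6\eta\qquad\text{and}\qquad\|\hat A_l-A_l\|\le6\eta,\quad l=1,\ldots,T.
\end{equation}
We work on this event.

Let $K$ be the integral operator on $\mathcal H_T$ with kernel
\[
C(S_T-S_T^*)=\int\{\cos(\xi'S_T)\cos(\xi'S_T^*)+\sin(\xi'S_T)\sin(\xi'S_T^*)\}\,\mu(d\xi).
\]
It is positive semidefinite, $\tr K=\mu(\R^d)\le\Lambda$, and $\langle h,Kh\rangle=J_T(h)^2$. Let $\Pi$ be the orthogonal projection onto $V_T$. The squared operator norm of $(I-\Pi)K^{1/2}$ equals $\Delta_T$, so the Hilbert--Schmidt norm satisfies $\|(I-\Pi)K\|_{HS}^2\le\Delta_T\tr K$. The two terms in $K-\Pi K\Pi=(I-\Pi)K+\Pi K(I-\Pi)$ are orthogonal. Hence, by Lemma \ref{lm.rec},
\[
\|K-\Pi K\Pi\|_{HS}^2\le2\Lambda\Delta_T\le54\Lambda^{-2}.
\]
The Hilbert--Schmidt norm is the $L^2$ norm of the kernel. Thus $C(S_T-S_T^*)$ is within $7.4/\Lambda$ of $V_T\otimes V_T$. This space contains the constants and is contained in the span of the coordinates of $\Psi_T\otimes\Psi_T^*$. The projection of $F_0(S_T-S_T^*)$ onto that span is $\Psi_T'A_T\Psi_T^*$. Put $f=\Psi_T'\hat A_T\Psi_T^*$, regarded as a function of $(Z,\zeta)$. By Lemma \ref{lm.band}, orthonormality and (\ref{good}),
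\[
\|f-F_0(Z)\|_2\le(7.4+1.2)/\Lambda+6\eta .
\]
By Jensen's inequality, the same bound holds for $\bar f=\E(f|Z)$.

It remains to consider the average over $\zeta^{(1)},\ldots,\zeta^{(N)}$ in (\ref{Fhat}). We have
\[
\|f\|_2=\|\hat A_T\|\le\|F\|_2+6\eta\le B+7\eta\le2B.
\]
The expected squared $L^2$ distance of this average from $\bar f$ is therefore at most $4B^2/N$. By Markov's inequality, the distance exceeds $1/\Lambda$ with probability at most $\delta/2$. Outside the two exceptional events,
\[
\|\hat F-F\|_2\le9.6/\Lambda+12\eta\le10/\Lambda .
\]
The bound on the sample size $(T+1)n$ follows from (\ref{par}). Each value of $\Psi_l$ requires at most $T$ products with matrices of order at most $p$, and there are $T$ eigendecompositions. The running time is thus polynomial.
\end{proof}

\subsection{Lemmas and proofs for Section \ref{Sec:3}}

\begin{lm}\label{lm.closed}
Let $Q$ be an $r\times d$ matrix with orthonormal rows. If $F\in\mathcal F_d$, then $\E\{F(Z)|QZ\}=F_Q(QZ)$ for some $F_Q\in\mathcal F_r$.
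\end{lm}
\begin{proof}
It is enough to treat one term $\sigma(v'Z)$. Put $s=\|Qv\|\le1$. If $s=0$, its conditional expectation is constant. Otherwise let $\tilde v=Qv/s$. Then $\E\{\cos(\lambda v'Z)|QZ=x\}=e^{-\lambda^2(1-s^2)/2}\cos(\lambda s\tilde v'x)$. Hence $\E\{\sigma(v'Z)|QZ=x\}$ is a finite constant plus $\int_0^\infty\{1-\cos(u\tilde v'x)\}\tilde q(u)\,du$, where
\[
\tilde q(u)=s^{-1}q(u/s)\exp\{-u^2(1-s^2)/(2s^2)\}.
\]
This function is nonincreasing and at most $2s/(\pi u^2)$.
\end{proof}

\begin{lm}\label{lm.proj}
Let $\theta=\Lambda^{-6}$ and $H=\E[F(Z)(ZZ'-I_d)]$. Suppose that $\|\tilde b-b\|\le\theta$ and $\|\tilde H-H\|\le\theta$, with $\tilde H$ symmetric. Let the rows of $Q$ be an orthonormal basis of the span of $\tilde b$ and the $\min(d,\Lambda^6)$ leading eigenvectors of $\tilde H$. Then $\|F(Z)-F_Q(QZ)\|_2\le4/\Lambda$.
\end{lm}
\begin{proof}
For a unit vector $v$, $\E[(1-\cos\lambda v'Z)(ZZ'-I_d)]=\lambda^2e^{-\lambda^2/2}vv'$. Thus
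\[
H=\sum_jw_jc_jv_jv_j',\qquad c_j=\int_0^\infty\lambda^2e^{-\lambda^2/2}q_j(\lambda)\,d\lambda\in[0,1].
\]
Let $x$ be a unit vector with $Qx=0$. Then $|x'b|\le\theta$, and $x'Hx\le3\theta$ by Lemma \ref{lm.eig}. Monotonicity of $q_j$ gives
\[
\int_0^\Lambda\lambda^2q_j(\lambda)\,d\lambda\le\Lambda^3\int_0^1u^2q_j(u)\,du\le e^{1/2}\Lambda^3c_j .
\]
Therefore, for every $z$,
\[
|x'\nabla C(z)|^2\le\mu(\R^d)\int(x'\xi)^2\mu(d\xi)\le e^{1/2}\Lambda^4\,x'Hx\le5\Lambda^{-2}.
\]
The Gaussian Poincar\'e inequality $\mathrm{Var}\,g\le\E\|\nabla g\|^2$, applied conditionally on $QZ$, now yields $\|C-\E(C|QZ)\|_2\le\sqrt5/\Lambda$. By Lemma \ref{lm.band}, the required norm is at most $\theta+(\sqrt5+1.2)/\Lambda\le4/\Lambda$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm2}]
Take $\Lambda=\lceil14/\ep\rceil$, $\theta=\Lambda^{-6}$ and $\beta=\theta^2/(16B^4)$. For small $c$, we have $\rho\le\Lambda^{-9}$. Let $\Xi=(Z,(ZZ'-I_d)/\sqrt2)$, where the second entry lies in the Euclidean space of symmetric matrices. Its coordinates in an orthonormal basis are orthonormal in $L^2$. By (\ref{psi}), the vector $\psi_\beta(Y)\Xi$ has covariance matrix at most $\beta^{-1}I$. By (\ref{psi}) and Bessel's inequality, its mean is within $\beta^{1/2}B^2+\rho=\theta/4+\rho$ of $(b,H/\sqrt2)$.

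Apply Proposition \ref{filter} to these vectors with $\gamma_1=\min\{\gamma_0,\theta^2\beta/(16C_0^2)\}$. This uses $O(d^2\log(2d)B^4\Lambda^{24})$ observations. By {\bf A3}, they can be coupled with a sample from $P$ so that each pair differs with probability at most $\gamma$. For small $c$ we have $\gamma\le\gamma_1/100$, so the fraction of differing pairs exceeds $\gamma_1$ with probability at most $1/100$. With probability at least $0.89$, the estimate of $(b,H/\sqrt2)$ thus has error at most $\theta/2+\rho\le\theta/\sqrt2$, and Lemma \ref{lm.proj} applies.

Condition on the resulting matrix $Q$, which has at most $\Lambda^6+1$ rows, and use new observations $(QZ_t,Y_t)$. By Lemma \ref{lm.closed} and Jensen's inequality, they satisfy {\bf A1}--{\bf A3} with $F_Q$ and the same $B$, $\rho$ and $\gamma$. In the reduced dimension, $p\le2\Lambda^{15}$ and hence $\eta\A^{3/2}\ge\Lambda^{-86}B^{-6}\ge\gamma$ for small $c$. Theorem \ref{thm1} with $\delta=1/10$ estimates $F_Q$ to within $10/\Lambda$ from $O(B^{12}\Lambda^{183})$ observations. Composing this estimate with $Q$ gives error at most $14/\Lambda\le\ep$, with probability at least $0.79$.
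\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm3}]
Take $\Lambda=\lceil56/\ep\rceil$, $\eta=\Lambda^{-9}$ and $\beta^{1/2}=\eta/(7s)$. With dots denoting derivatives of the scalar score,
\[
-0.45\le\dot\psi_\beta\le1=\dot\psi_\beta(0),\qquad|\ddot\psi_\beta|\le2\beta^{1/2}.
\]
Let $\kappa_0=\E\psi_\beta(e)$ and $\kappa_1=\E\dot\psi_\beta(e)$. On $\{|e|\le s\}$ we have $\dot\psi_\beta(e)\ge1-\eta$. Hence $1\ge\kappa_1\ge(1-\eta-0.45)/2\ge1/4$, and $\kappa_0+\kappa_1F\in\mathcal F_d$. From $|F(z)|\le|b'z|+\sum_jw_j|v_j'z|$ we get $\|F\|_2\le2$ and $\|F^2\|_2\le4\sqrt3<7$. Taylor's theorem and the independence of $e$ and $Z$ give
\[
\|\E\{\psi_\beta(Y)|Z\}-\kappa_0-\kappa_1F\|_2\le\beta^{1/2}\|F^2\|_2\le\eta,\qquad|\E\dot\psi_\beta(Y)-\kappa_1|\le4\beta^{1/2}.
\]
Theorem \ref{thm1} therefore applies to $(Z,\psi_\beta(Y))$ with $B=\beta^{-1/2}$, $\gamma=0$ and $\delta=1/10$. It gives $\tilde F$ with $\|\tilde F-\kappa_0-\kappa_1F\|_2\le10/\Lambda$.

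Let $\hat\kappa$ be the average of $\dot\psi_\beta(Y_t)$ over $20\Lambda^2$ observations, moved to the nearest point of $[1/4,1]$. By Chebyshev's inequality, $|\hat\kappa-\kappa_1|\le2/\Lambda$ with probability at least $19/20$. On both events, $\hat F=\tilde F/\hat\kappa$ satisfies
\[
\|\hat F-F-\kappa_0/\hat\kappa\|_2\le4\big(10/\Lambda+2\|F\|_2/\Lambda\big)\le56/\Lambda\le\ep. \qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm4}]
We first verify Table \ref{tab}. Every $\varphi$ in it has a linear odd part and satisfies $|\varphi(t)|\le|t|$. The first two rows follow from the representation of $|t|$.

In the other rows, the last column is the Fourier transform of $\ddot\varphi$. For softplus, $\ddot\varphi$ is the logistic density, whose characteristic function is $\pi\lambda/\sinh(\pi\lambda)$. GELU and SiLU have the form $tL(t)$, with $L$ the normal or logistic distribution function. If $\chi$ is the corresponding characteristic function, the transform of $\ddot\varphi$ is $\chi(\lambda)-\lambda\dot\chi(\lambda)$, which gives the stated entries. By Fourier inversion, $\ddot\varphi(t)=\int_0^\infty\lambda^2q(\lambda)\cos(\lambda t)\,d\lambda$, and two integrations give the representation (\ref{act}) of the even part. The three functions $q$ are
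\[
\frac{1}{\lambda\sinh(\pi\lambda)},\qquad\frac{(1+\lambda^{-2})e^{-\lambda^2/2}}{\pi},\qquad\frac{\pi\coth(\pi\lambda)}{\sinh(\pi\lambda)},
\]
and all are decreasing. All entries of the last column are at most $2$. For SiLU this follows from $\sinh^2x=(\cosh x-1)(\cosh x+1)\ge(x^2/2)\cosh x$. Thus each even part belongs to $\mathcal A$.

If $\sigma\in\mathcal A$ is represented by $q$ and $r>0$, then $\sigma(rt)/r$ is represented by $r^{-2}q(\lambda/r)$ and also belongs to $\mathcal A$. Discarding terms with $u_j=0$, and taking $v_j=u_j/\|u_j\|$ and $w_j=a_j\|u_j\|$, we see that $F\in\mathcal F_d$. Moreover, $|F(z)|\le\sum_jw_j|v_j'z|$ implies $\|F^2\|_2\le\sqrt3$, and so $\|\E(Y^2|Z)\|_2\le2+s^2$. The remaining assertions follow from Theorem \ref{thm1} with $\Lambda=\lceil10/\ep\rceil$ and from Theorem \ref{thm2}.
\end{proof}

\end{document}
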